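\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fk}{\mathbb F}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Vc}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Divergence of Burnett coefficients]{Divergence of Burnett coefficients\\in reversible lattice gases}
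\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mode-coupling theory predicts that the corrections to Fick's law in a diffusive particle system cannot be continued to all orders, because the Burnett coefficients eventually diverge. We prove this for speed-change exclusion processes on $\Z^d$ that are reversible under Bernoulli measures, in every dimension and with no gradient or smallness condition. The coefficient of even order $n$ exists if $n<d+2$. For $n\ge d+2$ it diverges at an explicit rate whenever the derivative of the diffusion matrix in the density is not zero. Both statements follow from the exact long-time asymptotics of the memory function, which we obtain by homogenization methods.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$, and let $c_1,\ldots,c_d$ be local functions on $\{0,1\}^{\Z^d}$ such that, for some $\lambda>0$,
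\begin{equation}\label{eq:rates}
\lambda\le c_i\le1,\qquad c_i(\eta)\text{ does not depend on }\eta_0,\eta_{e_i}.
\end{equation}
We write $b=(x,i)$ for the bond $\{x,x+e_i\}$ and set $c_b:=\tau_xc_i$, where $\tau_x$ denotes the shift, $\tau_x\eta_z=\eta_{z+x}$. The speed-change exclusion process is the Markov process with generator
\[Lf(\eta):=\sum_bc_b(\eta)\big(f(\eta^b)-f(\eta)\big),\]
where $\eta^b$ is obtained from $\eta$ by exchanging the two occupation variables on $b$. It is reversible under the Bernoulli product measure of any density $\rho\in(0,1)$. We fix $\rho$, denote by $\la\cdot\ra$ the expectation and by $\la\cdot,\cdot\ra$ the scalar product of $\Ld^2$, and set $\chi:=\rho(1-\rho)$ and $\xi_x:=\chi^{-1/2}(\eta_x-\rho)$. The Dirichlet form is
\[\Ec(f,g)=\sum_b\la\nabla_bf,c_b\nabla_bg\ra,\qquad f(\eta^b)-f(\eta)=:(\xi_x-\xi_{x+e_i})\nabla_bf,\]
where $\nabla_bf$ does not depend on $\eta_x,\eta_{x+e_i}$. The diffusion matrix $D=D(\rho)$ is the symmetric matrix given by
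\begin{equation}\label{eq:D}
k\cdot Dk=\inf_{\varphi\text{ local}}\ \sum_{i=1}^d\Big\la c_i\Big(k_i+\nabla_{(0,i)}\sum_x\tau_x\varphi\Big)^2\Big\ra.
\end{equation}

By translation invariance, a small perturbation of the mean density evolves by convolution with $S(x,t):=\la\xi_x,e^{tL}\xi_0\ra$. We study the Taylor expansion at the origin of the Fourier symbol $\hat S(k,t):=\sum_xe^{-ik\cdot x}S(x,t)$, written as
\begin{equation}\label{eq:Burnett}
\partial_t\log\hat S(k,t)=\sum_{n=2,4,6,\ldots}B_n(k,t),
\end{equation}
where $B_n(\cdot,t)$ is a homogeneous polynomial of degree $n$. Its limit as $t\uparrow\infty$, if it exists, is the \emph{Burnett coefficient of order $n$}. The first one gives Fick's law, in view of the classical formula~\cite[Part~II, Section~2.2]{Spohn}
\begin{equation}\label{eq:GK}
\lim_{t\uparrow\infty}\frac1{2t}\sum_x(k\cdot x)^2S(x,t)=k\cdot Dk.
\end{equation}
The next ones would give corrections to the heat equation involving $n$ derivatives. (The one of order $4$ is often called the super-Burnett coefficient.) The problem is to decide which of them exist.

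Let $Q$ be the orthogonal projection onto the complement of $1$ and of all the $\xi_x$'s, and let $T_t$ be the semigroup on $Q\Ld^2$ associated with the restriction of $\Ec$. The projection method of Mori and Zwanzig~\cite{Mori} takes the following form, which we justify in Appendix~\ref{app}.

\begin{lem}\label{lem:MZ}
Set $w:=QL\xi_0$ and
\[\omega(k):=2\sum_{i=1}^d\la c_i\ra(1-\cos k_i),\qquad M(k,t):=\sum_xe^{-ik\cdot x}\la\tau_xw,T_tw\ra.\]
There is $\kappa>0$ such that $\hat S$ and $M$ are continuous on $\{k\in\C^d:|\operatorname{Im}k|<\kappa\}\times[0,\infty)$, are even and analytic in $k$, and satisfy
\begin{equation}\label{eq:MZ}
\partial_t\hat S(k,t)=-\omega(k)\hat S(k,t)+\int_0^tM(k,s)\hat S(k,t-s)\,ds.
\end{equation}
\end{lem}

The answer thus depends on the decay of the \emph{memory function} $M$. Physicists have long argued that this decay is only algebraic, because a density wave couples to pairs of density waves. The resulting breakdown of the expansion beyond Fick's law was predicted by de Schepper, van Beijeren, and Ernst~\cite{dSvBE} for self-diffusion in fluids, and by van Beijeren~\cite{vB} for purely diffusive systems such as lattice gases. More recently, the corresponding ``one-loop'' correction to $\hat S$ was computed by effective field theory and tested numerically~\cite{CDH,MAD}.

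On the rigorous side, Burnett coefficients are known to exist for the periodic Lorentz gas with finite horizon~\cite{CD,Det}, where there is no such coupling. For the present model, the hydrodynamic limit and the equilibrium fluctuations were obtained in~\cite{FUY,Fun}, and a quantitative theory was developed in~\cite{FGW}. The closest results are due to Gu and Yang~\cite{GY}, who found the leading term $Ct^{-d/2}$ in the variance of $e^{tL}f$ with an error $o(t^{-(d+\delta)/2})$ for some $\delta>0$, and to Gu, Yang, and Zhao~\cite{GYZ} and Gu and Zhou~\cite{GZ}, who found scaling limits of quadratic observables. These results describe the Gaussian theory with constant diffusion matrix $D$. We are not aware of a proof of the above predictions, which concern the first nonlinear correction to that theory.

Our main result determines which Burnett coefficients exist. The map $\rho\mapsto D(\rho)$ is smooth~\cite{Ber}, and we set
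\[D':=\frac{dD}{d\rho}(\rho),\qquad\sigma:=\frac{\chi}{2(8\pi)^{d/2}\sqrt{\det D}}.\]

\begin{theor}\label{th:Burnett}
Let $d\ge1$, assume~\eqref{eq:rates}, and let $n\ge2$ be even and $k\in\R^d$.
\begin{enumerate}
\item[\emph{(i)}] If $n<d+2$, then $B_n(k,t)$ has a finite limit as $t\uparrow\infty$.
\item[\emph{(ii)}] If $n\ge d+2$, then as $t\uparrow\infty$,
\[B_n(k,t)=\bigg(\sigma\,(k\cdot D'k)^2\,\frac{(\frac12k\cdot Dk)^{\frac n2-2}}{(\frac n2-2)!}+o(1)\bigg)\int_1^ts^{\frac{n-d}2-2}\,ds.\]
\end{enumerate}
In particular, if $D'\ne0$, the Burnett coefficient of order $n$ exists if and only if $n<d+2$.
\end{theor}

For instance, if $D'\ne0$, then $B_4$ grows like $\sqrt t$ for $d=1$ and like $\log t$ for $d=2$. For $d=3$ it converges, and $B_6$ grows like $\sqrt t$. The theorem is a consequence of the mode-coupling formula for the memory function, which we prove with its exact constant.

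\begin{theor}\label{th:memory}
Let $d\ge1$ and assume~\eqref{eq:rates}. Locally uniformly on $\{k\in\C^d:|\operatorname{Im}k|<\kappa\}$,
\[\lim_{t\uparrow\infty}t^{2+\frac d2}M\big(\tfrac k{\sqrt t},t\big)=\bar M(k):=\sigma\,(k\cdot D'k)^2\,e^{-\frac12k\cdot Dk}.\]
\end{theor}

In low dimensions this tail is the leading correction to diffusion, and we recover in Fourier variables the one-loop formula of~\cite{CDH,MAD}.

\begin{cor}\label{cor:loop}
Let $d\le2$, and set $\e_t:=t^{-1/2}$ if $d=1$ and $\e_t:=t^{-1}\log t$ if $d=2$. As $t\uparrow\infty$, uniformly for $k\sqrt t$ in bounded subsets of $\R^d$,
\[\hat S(k,t)=e^{-tk\cdot Dk}\Big(1+\sigma\,(k\cdot D'k)^2\int_1^t(t-s)\,s^{-\frac d2}e^{\frac s2k\cdot Dk}\,ds+o(\e_t)\Big).\]
\end{cor}

\begin{rem}
The map $\rho\mapsto D(\rho)$ is in fact real analytic on $(0,1)$ (cf.\ Lemma~\ref{lem:Dprime}). Unless it is constant, the condition $D'\ne0$ therefore holds outside a discrete set of densities. Since~\eqref{eq:D} yields $\la c_i^{-1}\ra^{-1}\le D_{ii}\le\la c_i\ra$, this map is not constant if some $c_i$ takes different values on the empty and the full configurations. Some condition is needed for divergence, as $M\equiv0$ for constant rates. At zeros of $D'$, Theorem~\ref{th:Burnett}(ii) only gives an upper bound. We do not treat lattice gases with non-product equilibrium measures.
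\end{rem}

We read the higher-order coefficients off the symbol of the averaged evolution, as is done in~\cite{DGL} for elliptic equations with random coefficients. This avoids constructing a corrector for each order. The main task is to describe the evolution of the current under $T_t$, whose variance is only of size $t^{-d-1}$. In the basis of products of the $\xi_x$'s, the evolution is a uniformly parabolic system on the finite subsets of $\Z^d$. In Section~\ref{sec:hom} we show that it homogenizes to a family of heat equations, in a norm that controls both the position and the size of the subsets. In Section~\ref{sec:cor} we construct a quantity that is exactly conserved by $T_t$, that measures the amplitude of the slowest relevant mode, and whose value on the current is $\sqrt\chi D'$. In Section~\ref{sec:tail} we conclude by an iteration over scales in the spirit of~\cite{AL,BKL}. Thanks to the conservation law, no rate of homogenization is needed.

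We write $\lesssim$ for $\le$ up to a constant that may depend on $d$, $\rho$, and the rates, but not on the time $t$ or on the scale $\ell$. Repeated direction indices are summed.

\section{Memory function and Burnett coefficients}\label{sec:Burnett}

In this section, we derive Theorem~\ref{th:Burnett} and Corollary~\ref{cor:loop} from Theorem~\ref{th:memory}. Let $\omega_m$, $M_m$, $\bar M_m$ be the Taylor terms of degree $m$ in $k$ of $\omega$, $M$, $\bar M$. They vanish unless $m\ge2$ is even (for $M_0$, see~\eqref{eq:MK} below). By Theorem~\ref{th:memory} and Cauchy's formula,
\begin{equation}\label{eq:Mm}
M_m(k,s)=s^{\frac{m-d}2-2}\big(\bar M_m(k)+o(|k|^m)\big)\qquad\text{as }s\uparrow\infty.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:Burnett}]
Equation~\eqref{eq:MZ} gives $\hat S(0,t)=1$. Dividing it by $\hat S(k,t)$ for $k$ close to $0$ and identifying Taylor terms, we find
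\begin{equation}\label{eq:rec}
B_n(t)=-\omega_n+\sum_{p\ge0}\frac1{p!}\sum_{m+n_1+\ldots+n_p=n}\int_0^tM_m(s)\prod_{a=1}^p\Big(-\int_{t-s}^tB_{n_a}\Big)\,ds,
\end{equation}
where all indices are even and at least $2$, and where $k$ is now fixed and omitted. Set
\[\beta_n(t):=1+\int_0^t(1+s)^{\frac{n-d}2-2}ds.\]
This function is bounded if $n<d+2$, grows like $\log t$ if $n=d+2$, and grows like $t^{(n-2-d)/2}$ if $n>d+2$. We argue by induction on $n$, so that $|B_{n_a}|\lesssim_{n,k}\beta_{n_a}$ in~\eqref{eq:rec}. By~\eqref{eq:Mm}, each integral in~\eqref{eq:rec} is then bounded by a multiple of
\begin{equation}\label{eq:prod}
\prod_{a=0}^p\beta_{n_a}(t),\qquad\text{where }n_0:=m+2p,\quad\text{so that}\quad\sum_{a=0}^p(n_a-2)=n-2.
\end{equation}

\step1 Case $n<d+2$.

\noindent
All the indices $n_0,\ldots,n_p$ are smaller than $d+2$. The integrands in~\eqref{eq:rec} converge for fixed $s$ as $t\uparrow\infty$, and they are dominated by a multiple of the integrable function $(1+s)^{(n_0-d)/2-2}$. Hence $B_n(t)$ converges. This applies in particular to $n=2$, and~\eqref{eq:GK} identifies the limit:
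\begin{equation}\label{eq:B2}
\lim_{t\uparrow\infty}B_2(t)=-\omega_2+\int_0^\infty M_2=-k\cdot Dk.
\end{equation}

\step2 Case $n\ge d+2$.

\noindent
Consider first a term with $n_a\ge4$ for some $a\ge1$. Then also $n_0\ge4$, so at least two of the numbers $n_a-2$ are positive. If $n=d+2$, the product in~\eqref{eq:prod} is bounded. If $n>d+2$, we have $\sum_a(n_a-2-d)_+<n-2-d$. In both cases the term is $o(\beta_n(t))$.

In the other terms, $n_1=\ldots=n_p=2$. By~\eqref{eq:B2}, the mean $-\frac1s\int_{t-s}^tB_2$ tends to $k\cdot Dk$ as $s\uparrow\infty$, uniformly in $t\ge s$. Since $\beta_n(t)\uparrow\infty$, we deduce from~\eqref{eq:Mm} that
\[\lim_{t\uparrow\infty}\frac{B_n(t)}{\beta_n(t)}=\sum_p\bar M_{n-2p}(k)\frac{(k\cdot Dk)^p}{p!}.\]
This is the Taylor term of degree $n$ of $\bar M(k)e^{k\cdot Dk}=\sigma(k\cdot D'k)^2e^{\frac12k\cdot Dk}$, which proves~(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loop}]
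Let $|k|^2t$ stay bounded and set $a:=k\cdot Dk$. By~\eqref{eq:MZ} and~\eqref{eq:B2}, the function $y(s):=e^{as}\hat S(k,s)$ satisfies $y(s)=1+\int_0^sh(r)y(s-r)\,dr$, where
\[h(s):=\omega_2(k)-\omega(k)-\int_s^\infty M_2(k,r)\,dr+\int_0^s\big(M(k,r)e^{ar}-M_2(k,r)\big)\,dr.\]
Here $\omega_2-\omega=O(|k|^4)$. As $\bar M_2=0$, the first integral is $O(|k|^2)$, and it is $o(|k|^2s^{-d/2})$ as $s\uparrow\infty$. The last integrand vanishes to order four at $k=0$, so it is $O(|k|^4)$ for bounded $r$. By Theorem~\ref{th:memory} and Cauchy's formula, it equals
\[r^{-\frac d2}\big(\sigma(k\cdot D'k)^2e^{ar/2}+o(|k|^4)\big)\qquad\text{as }r\uparrow\infty,\ r\le t.\]
Since $\beta_4(t)\simeq t\e_t\uparrow\infty$, we get $\int_0^t|h|=O(\e_t)$, and $\int_0^th$ equals the stated correction up to $o(\e_t)$. The integral equation then gives $y(t)=1+\int_0^th+O(\e_t^2)$.
\end{proof}

\section{Homogenization of the projected dynamics}\label{sec:hom}

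The products $\xi_A:=\prod_{z\in A}\xi_z$, for finite $A\subset\Z^d$, form an orthonormal basis of $\Ld^2$. We identify $f$ with its coefficients $f_A:=\la f,\xi_A\ra$ and call $|A|$ the \emph{degree}. Local functions are those with finitely many nonzero coefficients, and $Q\Ld^2$ consists of the functions supported in degrees $\ge2$. The endpoints of a bond $b=(x,i)$ are always denoted by $x$ and $y=x+e_i$. We then have
\[(\nabla_bf)_E=f_{E\cup y}-f_{E\cup x}\quad\text{if }E\cap b=\varnothing,\qquad(\nabla_bf)_E=0\quad\text{otherwise}.\]
Let $\Lambda_R:=[-R,R]^d\cap\Z^d$, and fix $r$ such that the $c_i$'s only depend on the sites of $\Lambda_r$. The matrix entries $\la\xi_E,c_b\xi_{E'}\ra$ are bounded by $1$, and they vanish unless $E\triangle E'\subset x+\Lambda_r$. We write $A^{z,z'}$ for the image of $A$ under the transposition of $z$ and $z'$, and we set $A^b:=A^{x,y}$ and $\|\nabla f\|^2:=\sum_b\|\nabla_bf\|^2$.

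\subsection{Weighted estimates}
A weight $W$ is a function on finite sets, and it acts by $(Wf)_A:=W(A)f_A$. For $\ell\ge1$ and $A\ne\varnothing$, we define
\[W_\ell(A):=\Big(e^{|A|}\sum_{z\in A}e^{|z|/\ell}\Big)^\kappa,\]
where $\kappa\in(0,1)$ will be fixed in Lemma~\ref{lem:weight}, and we set
\[\|f\|_\ell:=\|W_\ell f\|,\qquad\|\nabla f\|_\ell^2:=\sum_{b,E}W_\ell(E\cup x)^2|(\nabla_bf)_E|^2.\]
With constants independent of $\kappa$, we have
\begin{gather}
|\log W_\ell(E\cup x)-\log W_\ell(E'\cup x)|\lesssim\kappa\qquad\text{if }E\triangle E'\subset x+\Lambda_r,\label{eq:W1}\\
\sum_b|\log W_\ell(A^b)-\log W_\ell(A)|^2\lesssim\ell^{-2}.\label{eq:W2}
\end{gather}
Indeed, in~\eqref{eq:W1} the sums in the definition of $W_\ell$ differ by $O(e^{|x|/\ell})$, and both contain the term $e^{|x|/\ell}$. In~\eqref{eq:W2}, moving $z\in A$ by one step changes $\log W_\ell$ by $O\big(\ell^{-1}e^{|z|/\ell}/\sum_{z'\in A}e^{|z'|/\ell}\big)$. It is essential that~\eqref{eq:W2} is uniform in $|A|$.

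Local functions are dense for the norm $\|f\|_\ell+\|\nabla f\|_\ell$, and likewise with $W_\ell$ replaced by $W_\ell^{-1}$ or by $1$. To see this, first truncate the degree, and then multiply by a Lipschitz cut-off function of $\frac1R\max_{z\in A}|z|$ with $R\uparrow\infty$. Since local functions form a core for $L$~\cite{Lig}, the domain of $\Ec$ is $\{f\in\Ld^2:\|\nabla f\|<\infty\}$.

The next estimate follows Davies' method~\cite{Dav}. It plays the role of the spatial cut-off estimate of~\cite{JLQY}.

\begin{lem}\label{lem:weight}
If $\kappa$ is small enough, then for all $\ell\ge1$, $t>0$, and $f\in Q\Ld^2$,
\[\|T_tf\|_\ell+\sqrt t\,\|\nabla T_tf\|_\ell\lesssim e^{Ct/\ell^2}\|f\|_\ell.\]
The same holds for $e^{tL}$ on functions of mean zero.
\end{lem}

\begin{proof}
The bounded weights $W:=W_\ell\wedge m$ satisfy~\eqref{eq:W1} and~\eqref{eq:W2} uniformly in $m\ge1$. Set $W_b(E):=W(E\cup x)$. By~\eqref{eq:W1} and Schur's test, $\|W_bc_bW_b^{-1}-c_b\|\lesssim\kappa$. By~\eqref{eq:W2}, for complex-valued $u$ of mean zero in the domain of $\Ec$,
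\[W_b^{-1}\nabla_b(W^2u)=W_b\nabla_bu+\varrho_b,\qquad\sum_b\|\varrho_b\|^2\lesssim\ell^{-2}\|Wu\|^2.\]
Extending $\Ec$ as a Hermitian form, we have
\[\Ec(W^2u,u)=\sum_b\big\la W_b\nabla_bu+\varrho_b,(W_bc_bW_b^{-1})W_b\nabla_bu\big\ra.\]
For $\kappa$ small and $|\vartheta|\le\frac\pi4$, Young's inequality then gives
\begin{equation}\label{eq:Garding}
\operatorname{Re}\,e^{i\vartheta}\Ec(W^2u,u)\ge\tfrac\lambda2\sum_b\|W_b\nabla_bu\|^2-C\ell^{-2}\|Wu\|^2.
\end{equation}
As $W$ preserves $Q\Ld^2$, we may test the equation for $u=T_zf$ with $W^2u$ along rays. This yields $\|WT_zf\|\le e^{C|z|/\ell^2}\|Wf\|$ for $|\arg z|\le\frac\pi4$. By Cauchy's formula, $t\|W\partial_tT_tf\|\lesssim e^{Ct/\ell^2}\|Wf\|$. The gradient bound follows from~\eqref{eq:Garding} and the identity $\Ec(W^2u,u)=-\la Wu,W\partial_tu\ra$. We finally let $m\uparrow\infty$. The proof for $e^{tL}$ is identical.
\end{proof}

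The scaling limit takes place in the Fock space $\Fk:=\bigoplus_{n\ge2}\Ld^2_{\rm sym}((\R^d)^n,\frac1{n!}dy)$. We define an isometry $I_\ell:Q\Ld^2\to\Fk$ by
\[(I_\ell f)_n(y_1,\ldots,y_n):=\ell^{\frac{nd}2}f_{\{\lfloor\ell y_1\rfloor,\ldots,\lfloor\ell y_n\rfloor\}}\]
if the points $\lfloor\ell y_a\rfloor$ are distinct, and by $0$ otherwise. Let $\|F\|_*$ be the norm in $\Fk$ with weight $(e^n\sum_ae^{|y_a|})^\kappa$ in degree $n$. Then $\|I_\ell f\|_*\simeq\|f\|_\ell$ uniformly in $\ell\ge1$.

\begin{lem}[Compactness]\label{lem:compact}
Let $s\ge2$, and let $u_\ell\in Q\Ld^2$ satisfy $\|u_\ell\|_\ell+\ell\|\nabla u_\ell\|_\ell\le1$ along a sequence $\ell\uparrow\infty$.
\begin{enumerate}
\item[\emph{(i)}] We have $\|\mathbf 1_{|A|\ge n}u_\ell\|_{s\ell}\le\delta_n$, where $\delta_n\to0$ is independent of $\ell$ and $u_\ell$.
\item[\emph{(ii)}] The sequence $I_{s\ell}u_\ell$ is precompact for $\|\cdot\|_*$. In particular, $I_\ell u_\ell$ is precompact in $\Fk$.
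\end{enumerate}
\end{lem}

\begin{proof}
The transposition of $x$ and $x+z$ is a product of $O(|z|)$ transpositions along bonds, each of which permutes the finite sets. The Cauchy--Schwarz inequality thus gives the standard moving particle estimate
\begin{equation}\label{eq:move}
\sum_x\sum_A|f_{A^{x,x+z}}-f_A|^2\lesssim|z|^2\|\nabla f\|^2.
\end{equation}

\step1 Proof of~(i).

\noindent
Let $u$ be supported in degree $n\ge2$, and set $N:=\|u\|_\ell+\ell\|\nabla u\|_\ell$ and $h:=W_\ell u$. By~\eqref{eq:W2}, we have $\|h\|+\ell\|\nabla h\|\lesssim N$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ratio}
\frac{W_{s\ell}(A)}{W_\ell(A)}\le\Big(\frac n{\sum_{z\in A}e^{|z|/\ell}}\Big)^{\frac\kappa2}\le1.
\end{equation}
Let $\mathcal B$ be the ball of radius $R:=2\ell\log n$ at the origin. If $A\not\subset\mathcal B$, the ratio~\eqref{eq:ratio} is at most $n^{-\kappa/2}$. Next choose $z\in\Z^d$ with $2R<|z|\le2R+1$. The map $(A,x)\mapsto A^{x,x+z}$ is injective on pairs with $x\in A\subset\mathcal B$, since $x+z$ is the only point of the image outside $\mathcal B$. By~\eqref{eq:move},
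\[n\sum_{A\subset\mathcal B}|h_A|^2\lesssim\|h\|^2+R^2\|\nabla h\|^2\lesssim(\log n)^2N^2.\]
Hence $\|u\|_{s\ell}^2\lesssim(n^{-\kappa}+n^{-1}\log^2n)N^2$. All squared norms are additive over degrees, so~(i) follows.

\step2 Proof of~(ii).

\noindent
By~(i) and~\eqref{eq:ratio}, it is enough to prove that $(I_\ell u_\ell)_n$ is precompact in $\Ld^2_{\rm loc}$ for each $n$. Set $v(x_1,\ldots,x_n):=(u_\ell)_{\{x_1,\ldots,x_n\}}$ for distinct points and $v:=0$ otherwise. Compare $v(x_1+z,x_2,\ldots,x_n)$ with $v(x_1,\ldots,x_n)$. If both tuples consist of distinct points, the difference is one of those in~\eqref{eq:move}. If only one of them does, it forms a set $A$ with $z\in A-A$. Therefore
\[\sum_{x_1,\ldots,x_n}|v(x_1+z,x_2,\ldots,x_n)-v(x_1,\ldots,x_n)|^2\lesssim_n\frac{|z|^2}{\ell^2}+\sum_{|A|=n}\mathbf 1_{z\in A-A}|(u_\ell)_A|^2.\]
The average of the right-hand side over $z\in\Lambda_{\delta\ell}$ is $O_n(\delta^2+(\delta\ell)^{-d})$. By symmetry, $v$ is then at distance $O_n(\delta)+o(1)$ from its average over translations by $(\Lambda_{\delta\ell})^n$. After rescaling, these averages change in $\Ld^2$ by $O_n(\delta^{-1}(|z|+\ell^{-1}))$ under a translation by $z\in(\R^d)^n$. For fixed $\delta$ they are locally precompact by the Riesz--Kolmogorov criterion, and we conclude by letting $\delta\downarrow0$.
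\end{proof}

\subsection{Convergence to the heat flow}\label{sec:conv}
We first recall the correctors behind~\eqref{eq:D}. Let $\Vc$ be the Hilbert space of vectors $q=(q_1,\ldots,q_d)$ with $q_i\in\Ld^2$ independent of $\eta_0,\eta_{e_i}$. We write $q_b:=\tau_xq_i$ and $(cq)_i:=c_iq_i$ (with no summation). Let $\Gc\subset\Vc$ be the closure of the set of vectors
\[\bar\nabla\varphi:=\Big(\nabla_{(0,i)}\sum_x\tau_x\varphi\Big)_{1\le i\le d},\qquad\varphi\text{ local}.\]
We may take $\varphi\in Q\Ld^2$ here, as $\bar\nabla$ vanishes in degrees $0$ and $1$. In particular, elements of $\Gc$ have mean zero. By translation invariance,
\begin{equation}\label{eq:divfree}
q\perp\Gc\quad\Longleftrightarrow\quad\sum_b\la q_b,\nabla_bf\ra=0\ \text{ for all local }f.
\end{equation}
By the Lax--Milgram lemma, there is a unique $\psi^j\in\Gc$ such that, setting $\gamma^j:=e_j+\psi^j$, the flux $q^j:=c\gamma^j$ is orthogonal to $\Gc$. Then $D_{ij}=\la\gamma^i,c\gamma^j\ra=\la q_i^j\ra$.

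For $g:\Z^d\to\R$, we use the creation and annihilation operators
\[(a_g^*f)_A:=\sum_{z\in A}g(z)f_{A\setminus z},\qquad(a_gf)_A:=\sum_{z\notin A}g(z)f_{A\cup z}.\]
They are adjoint to each other, and their norm between degrees $n-1$ and $n$ is at most $\sqrt n\,\|g\|_{\ell^2}$. Let $\Pi_b$ be the operator that deletes the coefficients of all sets that meet $b$. It commutes with $c_b$ and satisfies $\Pi_ba_g^*\Pi_b=\Pi_ba_g^*$. Setting $\nabla_bg:=g(y)-g(x)$, the definitions give
\begin{align}
\nabla_ba_g^*f&=\Pi_b\big(a_g^*\nabla_bf+(\nabla_bg)f\big),\label{eq:com1}\\
(\nabla_ba_gf)_E&=(a_g\nabla_bf)_E-(\nabla_bg)f_{E\cup b},\qquad E\cap b=\varnothing.\label{eq:com2}
\end{align}
Moreover, $a_g^*$ is a sum of single-site operators, so that $[c_b,a_g^*]$ only involves the sites on which $c_b$ depends. This commutator has norm $O(\sup|g|)$.

Let $\bar T_t$ be the heat semigroup on $\Fk$, with generator $\triangle_D:=\sum_{a=1}^n\nabla_{y_a}\cdot D\nabla_{y_a}$ in degree $n$. For $s\ge1$ we define its rescaled version
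\[(R_sF)_n(y):=s^{\frac{nd}2}(\bar T_{s^2-1}F)_n(sy),\]
which satisfies $R_sR_{s'}=R_{ss'}$. The following is a version for $T_t$ of the equilibrium fluctuation results of~\cite{Fun,GZ}. We prove it by the method of oscillating test functions~\cite{MT}.

\begin{prop}\label{prop:hom}
Let $f_\ell\in Q\Ld^2$ satisfy $\|f_\ell\|_\ell\le1$ and $I_\ell f_\ell\rightharpoonup F$ in $\Fk$ along a sequence $\ell\uparrow\infty$. Then for all $s\ge2$,
\[\big\|I_{s\ell}T_{(s^2-1)\ell^2}f_\ell-R_sF\big\|_*\to0.\]
\end{prop}

\begin{proof}
Fix $g\in C_c^\infty(\R^d)$, $n\ge2$, and $\delta\in(0,1)$. In the first two steps we construct local functions $G_\ell\in Q\Ld^2$, with $I_\ell G_\ell\to g^{\otimes n}$ and $\ell\|\nabla G_\ell\|$ bounded, that have the following property. If $u=u_\ell\in Q\Ld^2$ satisfies $\|u\|_\ell+\ell\|\nabla u\|_\ell\le1$ and $I_\ell u\to U$ in $\Fk$, then
\begin{equation}\label{eq:claim}
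\limsup_{\ell\uparrow\infty}\big|\ell^2\Ec(u,G_\ell)+\la U,\triangle_Dg^{\otimes n}\ra\big|\le C_{g,n}\,\delta.
\end{equation}

\step1 Test functions.

\noindent
Choose local $\varphi^j\in Q\Ld^2$ such that $\tilde q^j:=c(e_j+\bar\nabla\varphi^j)$ satisfies $\|\tilde q^j-q^j\|\le\delta$. Set $g_\ell:=\ell^{-d/2}g(\frac\cdot\ell)$, $a:=a_{g_\ell}$, $Z:=\frac1{(n-1)!}a^{n-1}$, and
\[\phi_\ell:=\ell^{-1-\frac d2}\sum_z\partial_jg(\tfrac z\ell)\,\tau_z\varphi^j,\qquad G_\ell:=\tfrac1{n!}(a^*)^n1+Z^*\phi_\ell.\]
The first term of $G_\ell$ has coefficients $\prod_{z\in A}g_\ell(z)$ for $|A|=n$. As $\|\phi_\ell\|=O_\delta(\ell^{-1})$, we get $I_\ell G_\ell\to g^{\otimes n}$. Iterating~\eqref{eq:com1}, we see that $\nabla_bG_\ell$ vanishes except for $O(\ell^d)$ bonds and that
\[\nabla_bG_\ell=\Pi_bZ^*(\nabla_bg_\ell+\nabla_b\phi_\ell)+O_\delta(\ell^{-2-\frac d2})\]
in $\Ld^2$, uniformly in $b$. We replace $\partial_jg(\frac z\ell)$ by $\partial_jg(\frac x\ell)$ in $\nabla_b\phi_\ell$, and we commute $c_b$ with $Z^*$ using $\|[c_b,a^*]\|=O(\ell^{-d/2})$. This gives
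\[c_b\nabla_bG_\ell=\ell^{-1-\frac d2}\big(\partial_jg(\tfrac x\ell)\,\Pi_bZ^*\tilde q_b^j+O_\delta(\ell^{-\frac12})\big).\]
In particular, $\ell\|\nabla G_\ell\|$ is bounded.

Now set $v:=Zu$. Since $W_\ell$ dominates every power of the degree, \eqref{eq:com2} yields
\[\sum_b\|\nabla_bv-Z\nabla_bu\|^2\lesssim_{g,n}\ell^{-2-d},\qquad\|v\|+\ell\|\nabla v\|\lesssim_{g,n}1.\]
By the Cauchy--Schwarz inequality, we deduce
\begin{equation}\label{eq:reduced}
\ell^2\Ec(u,G_\ell)=\ell^{1-\frac d2}\sum_b\partial_jg(\tfrac x\ell)\,\la\nabla_bv,q_b^j\ra+O_{g,n}(\delta)+o(1).
\end{equation}
After a summation by parts, the contribution of the mean $\la q_i^j\ra=D_{ij}$ to the sum is
\[-\ell^{-\frac d2}\sum_x(\nabla\cdot D\nabla g)(\tfrac x\ell)\,v_{\{x\}}+o(1).\]
As $v_{\{x\}}=\sum_{|A|=n,\,A\ni x}u_A\prod_{z\in A\setminus x}g_\ell(z)$, this converges to $-\la U,\triangle_Dg^{\otimes n}\ra$.

\step2 Compensated compactness.

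\noindent
To obtain~\eqref{eq:claim} from~\eqref{eq:reduced}, it remains to show that for $h\in C_c^\infty(\R^d)$ and $q\perp\Gc$ of mean zero,
\begin{equation}\label{eq:divcurl}
\sum_bh(\tfrac x\ell)\,\la\nabla_bv,q_b\ra=o(\ell^{\frac d2-1}).
\end{equation}
Let $\theta(A)$ be the value of $h(\frac\cdot\ell)$ at the barycenter of $A$. Applying~\eqref{eq:divfree} to $\theta v$, we get
\begin{equation}\label{eq:dc2}
\sum_{b,E}(q_b)_E\,\theta(E\cup x)(\nabla_bv)_E=-\sum_{b,E}(q_b)_E\big(\theta(E\cup y)-\theta(E\cup x)\big)v_{E\cup y}.
\end{equation}
Write $E=x+E_0$, so that $(q_b)_E=(q_i)_{E_0}$. For given $i$ and $E_0$, only $O(\ell^d)$ values of $x$ contribute. The left-hand side is thus $O(\ell^{d/2}\|q\|\|\nabla v\|)$. On the right-hand side, each set $A$ occurs as $E\cup y$ at most $d|A|$ times, and the increment of $\theta$ is $O(\frac1{\ell|A|})$. This side is thus $O(\ell^{d/2-1}\|q\|\|v\|)$, for any $q\in\Vc$. By density, these two bounds justify~\eqref{eq:dc2} for non-local $v$.

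Let $z_0$ be the barycenter of $E_0\cup\{0\}$. The left-hand sides of~\eqref{eq:divcurl} and~\eqref{eq:dc2} differ by at most
\[\|\nabla v\|\Big(\sum_{i,E_0}|(q_i)_{E_0}|^2\sum_x\big|h(\tfrac{x+z_0}\ell)-h(\tfrac x\ell)\big|^2\Big)^\frac12,\]
which is $o(\ell^{d/2-1})$ by dominated convergence. To show that the right-hand side of~\eqref{eq:dc2} is $o(\ell^{d/2-1})$, the above bound allows us to replace $q$ there by a local vector of mean zero. Then only coefficients $v_A$ with $|A|\ge2$ and $A$ of bounded diameter occur. Their $\ell^2$-norm is controlled by the norm of $u$ on the sets of bounded degree that contain two points at bounded distance. The latter tends to $0$, since $I_\ell u$ converges strongly and the diagonals are Lebesgue-negligible. This proves~\eqref{eq:divcurl}.

\step3 Identification of the limit.

\noindent
Set $u_\ell(t):=T_{t\ell^2}f_\ell$. By Lemma~\ref{lem:weight}, $\|u_\ell(t)\|_\ell+\ell\sqrt t\,\|\nabla u_\ell(t)\|_\ell\lesssim e^{Ct}$, and by the spectral theorem $\|\partial_tu_\ell(t)\|\le\frac1t$. By Lemma~\ref{lem:compact} and the Arzel\`a--Ascoli theorem, there is a subsequence along which $I_\ell u_\ell(t)\to U(t)$ in $\Fk$ for all $t>0$. In the identity
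\[\la u_\ell(t)-f_\ell,G_\ell\ra=-\int_0^t\ell^2\Ec(u_\ell(t'),G_\ell)\,dt',\]
the integrand is $O(1/\sqrt{t'})$. We apply~\eqref{eq:claim} for each $t'$ and then let $\delta\downarrow0$, which gives
\[\la U(t)-F,g^{\otimes n}\ra=\int_0^t\la U(t'),\triangle_Dg^{\otimes n}\ra\,dt'.\]
The functions $g^{\otimes n}$ span a dense subspace of $H^2_{\rm sym}((\R^d)^n)$, so uniqueness for the heat equation gives $U(t)=\bar T_tF$. Taking $t=s^2-1$ and dilating, we get the stated convergence in $\Fk$. By Lemma~\ref{lem:compact}(ii), it also holds for $\|\cdot\|_*$.
\end{proof}

We end this section with the large-scale behavior of the limiting flow. Let $p_t$ be the heat kernel of $\nabla\cdot D\nabla$ on $\R^d$. Define $H_j\in\Fk$, of degree $2$, and the first moments $m_j$ by
\[H_j:=-e_j\cdot(\nabla_{y_1}+\nabla_{y_2})\big(p_1(y_1)p_1(y_2)\big),\qquad m_j(F):=\frac12\int e_j\cdot(y_1+y_2)\,F_2(y)\,dy.\]

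\begin{lem}\label{lem:heat}
If $\|F\|_*<\infty$ and $\int F_n=0$ for all $n\ge2$, then for all $s\in\{2,4,8,\ldots\}$,
\[\big\|s^{d+1}R_sF-m_j(F)H_j\big\|_*\lesssim s^{-\frac12}\|F\|_*.\]
\end{lem}

\begin{proof}
We first treat large degrees. For any $F$ with $\|F\|_*<\infty$, the functions $f_\ell:=I_\ell^*F$ satisfy $\|f_\ell\|_\ell\lesssim\|F\|_*$ and $I_\ell f_\ell\to F$. Lemma~\ref{lem:weight}, Lemma~\ref{lem:compact}(i), and Proposition~\ref{prop:hom} then show that $R_2$ has norm $O(\delta_n)$ for $\|\cdot\|_*$ in degrees $\ge n$. Choose $n_0\ge3$ such that this norm is at most $2^{-d-2}$. By iteration, $R_s$ has norm at most $s^{-d-2}$ in degrees $\ge n_0$.

For each of the degrees $n<n_0$, we write
\[(R_sF)_n(y)=s^{-\frac{nd}2}\int p_{1-s^{-2}}^{\otimes n}(y-\tfrac zs)\,F_n(z)\,dz\]
and use Taylor's formula in $\frac zs$. The weighted norms of the translated Gaussians and of their derivatives are $O(e^{\frac\kappa2\max_a|z_a|})$, while $\int(1+|z|^2)e^{\frac\kappa2\max_a|z_a|}|F_n|\lesssim\|F\|_*$. The term of order zero vanishes by assumption. For $n\ge3$ we thus get the bound $Cs^{-nd/2-1}\|F\|_*\le Cs^{-d-3/2}\|F\|_*$. For $n=2$, the symmetry of $F_2$ gives $(R_sF)_2=s^{-d-1}m_j(F)H_j+O(s^{-d-2}\|F\|_*)$.
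\end{proof}

\section{Two-particle corrector}\label{sec:cor}

We call $f\in Q\Ld^2$ \emph{neutral} if $\|f\|_\ell<\infty$ for some $\ell$ and if $\sum_{|A|=n}f_A=0$ for all $n\ge2$. By~\eqref{eq:rates}, the projected currents
\[J_i:=(c_i-\la c_i\ra)(\xi_{e_i}-\xi_0),\qquad1\le i\le d,\]
are neutral. The moments $m_j$ are conserved by the heat flow, and we now construct their exact microscopic counterparts.

\begin{prop}\label{prop:cons}
The semigroup $T_t$ preserves neutral functions. Moreover, there are linear forms $\Psi_1,\ldots,\Psi_d$ on neutral functions such that
\begin{enumerate}
\item[\emph{(i)}] $\Psi_j(T_tf)=\Psi_j(f)$ for all $t\ge0$;
\item[\emph{(ii)}] $|\ell^{-d-1}\Psi_j(f)-m_j(I_\ell f)|\le o(1)\|f\|_\ell$ as $\ell\uparrow\infty$, uniformly in $f$;
\item[\emph{(iii)}] $\Psi_j(J_i)=\sqrt\chi\,D'_{ij}$.
\end{enumerate}
\end{prop}

We work with formal series $\Phi=(\Phi_A)_A$ that need not be square-summable. The operators $\nabla_b$, $c_b$, and $a_g^*$ are well defined on such series. We use the spectral gap of the symmetric simple exclusion process~\cite{Qua,CLR} in the following form. If $\Omega_{n,R}$ is the collection of subsets of $\Lambda_R$ of size $n$, then for all $n$ and $R\ge1$,
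\begin{equation}\label{eq:gap}
\operatorname{osc}_{n,R}(\Phi)^2:=\inf_{\mu\in\R}\sum_{A\in\Omega_{n,R}}|\Phi_A-\mu|^2\le C_dR^2\sum_{b\subset\Lambda_R}\sum_{A\in\Omega_{n,R}}|\Phi_{A^b}-\Phi_A|^2.
\end{equation}

\begin{lem}[Sublinearity]\label{lem:sub}
Every $\psi\in\Gc$ has a potential, that is, a formal series $\Phi$ supported in degrees $\ge2$ such that $\nabla_b\Phi=\psi_b$ for all $b$. It is unique up to one additive constant in each degree. These constants can be chosen, depending on $\ell$, in such a way that $\|W_\ell^{-1/2}\Phi\|$ is finite for all $\ell\ge1$ and is $o(\ell^{1+d/2})$ as $\ell\uparrow\infty$.
\end{lem}

\begin{proof}
If $\psi=\bar\nabla\varphi$ with $\varphi\in Q\Ld^2$ local, we take $\Phi=\sum_x\tau_x\varphi$. Any two sets of the same size are connected by transpositions along bonds. This gives uniqueness, and it gives existence for all $\psi\in\Gc$ by passing to the limit after fixing one coefficient in each degree.

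By~\eqref{eq:gap}, we have $\operatorname{osc}_{n,R}(\Phi)\lesssim R^{1+d/2}\|\psi\|$. If $\psi=\bar\nabla\varphi$, we even have $\operatorname{osc}_{n,R}(\Phi)\le C_\varphi R^{d/2}$. By approximation, there is a function $\e(R)\downarrow0$, independent of $n$, such that
\[\operatorname{osc}_{n,R}(\Phi)\le\e(R)R^{1+\frac d2}.\]
Fix $n$, let $K\ge1$, and set $R_m:=2^mKn\ell$ and $\Omega_m:=\Omega_{n,R_m}$. We choose the constant in degree $n$ so that $\Phi$ has mean zero on $\Omega_0$. The mean of $\Phi$ on $\Omega_m$ is then at most $|\Omega_0|^{-1/2}\operatorname{osc}_{n,R_m}(\Phi)$ in absolute value. Since $|\Lambda_{R_0}|\ge2n$, we have $|\Omega_m|\le C^{mn}|\Omega_0|$ with $C=C(d)$. Hence, for all $m\ge0$,
\[\|\Phi\|_{\ell^2(\Omega_m)}\le2C^{mn/2}\e(\ell)R_m^{1+\frac d2}.\]
On the other hand, $W_\ell\ge e^{\kappa n}$ on $\Omega_0$, and $W_\ell\ge e^{\kappa n}\exp(\kappa2^{m-1}Kn)$ on $\Omega_m\setminus\Omega_{m-1}$. For $K$ large enough, depending only on $d$ and $\kappa$, we can sum over $m$. The part of degree $n$ of $W_\ell^{-1/2}\Phi$ then has norm $O(e^{-\kappa n/2}(n\ell)^{1+d/2}\e(\ell))$, and it remains to sum over $n$.
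\end{proof}

Let $\alpha^*,\alpha$ denote the operators $a_g^*,a_g$ for $g\equiv1$. The commutator $c_i':=[c_i,\alpha^*]$ only involves the sites on which $c_i$ depends, and thus defines a bounded operator $c'$ on $\Vc$. The next lemma relates it to $D'$. The idea of differentiating with respect to $\rho$ in the basis $(\xi_A)_A$ comes from~\cite{LOV,Ber}.

\begin{lem}\label{lem:Dprime}
The map $\rho\mapsto D(\rho)$ is real analytic on $(0,1)$, and $\la\gamma^i,c'\gamma^j\ra=\sqrt\chi\,D'_{ij}$.
\end{lem}

\begin{proof}
In terms of coefficients, the spaces $\Vc$ and $\Gc$ do not depend on $\rho$, and only the matrix of $c$ does. Write $\rho=\sin^2\vartheta$. At a single site, the functions $1$ and $\xi$, multiplied by the square root of the Bernoulli weights, are the vectors $(\cos\vartheta,\sin\vartheta)$ and $(-\sin\vartheta,\cos\vartheta)$. The derivative of the first vector is the second, and the derivative of the second is minus the first. The matrix of $c$ is therefore analytic in $\vartheta$, with
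\[\partial_\vartheta c=[c,\alpha^*-\alpha]=c'+(c')^*.\]
By uniform ellipticity, $\gamma^j$ and $D$ are analytic too. Since $\partial_\vartheta\gamma^j\in\Gc$, $c\gamma^j\perp\Gc$, and $\frac{d\rho}{d\vartheta}=2\sqrt\chi$, differentiating $D_{ij}=\la\gamma^i,c\gamma^j\ra$ gives
\[2\sqrt\chi\,D'_{ij}=\la\gamma^i,(c'+(c')^*)\gamma^j\ra.\]

It remains to check that $c'-(c')^*$ does not contribute. We have $\xi_z^2=1+\nu\xi_z$ with $\nu:=\chi^{-1/2}(1-2\rho)$. Multiplication by $\xi_z$ is thus the operator $a_{\delta_z}^*+a_{\delta_z}+\nu a_{\delta_z}^*a_{\delta_z}$, and it commutes with $c$. Summing over $z$, we obtain $c'-(c')^*=\nu[N,c]$, where $N$ is the weight $N(A)=|A|$. The bounded weight $N_m:=N\wedge m$ vanishes on constants. It also preserves $\Gc$, since $\bar\nabla$ lowers the degree by exactly one. Hence $N_m\gamma^j\in\Gc$, so that
\[\la\gamma^i,[N_m,c]\gamma^j\ra=\la N_m\gamma^i,q^j\ra-\la q^i,N_m\gamma^j\ra=0.\]
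The operators $[N_m,c]$ are uniformly bounded by Schur's test, and they converge entrywise, hence weakly, to $[N,c]$. We conclude that $\la\gamma^i,(c'-(c')^*)\gamma^j\ra=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cons}]
The argument has three steps.

\step1 Construction, and proof of~(ii).

\noindent
By the Lax--Milgram lemma, there is $\tilde\psi^j\in\Gc$ such that
\[\varpi^j:=c'\gamma^j+c\tilde\psi^j\perp\Gc.\]
Let $\Phi^j$ and $\tilde\Phi^j$ be potentials of $\psi^j$ and $\tilde\psi^j$. We define the formal series
\[X^j:=\sum_x(e_j\cdot x)\,\xi_x+\Phi^j,\qquad Y^j:=\alpha^*X^j+\tilde\Phi^j,\]
and for neutral $f$ we set $\Psi_j(f):=\sum_{n\ge2}\sum_{|A|=n}Y_A^jf_A$. Note that $Y^j$ is supported in degrees $\ge2$. A change of constants in the potentials changes $Y^j$ by one constant in each degree, which does not affect $\Psi_j(f)$. Given $\ell$, we may thus normalize the potentials as in Lemma~\ref{lem:sub}.

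For $z\in A$ and $|A|\ge2$, we have $W_\ell(A)^2\ge W_\ell(A\setminus z)\,e^{\kappa|A|}e^{\kappa|z|/\ell}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:create}
\|W_\ell^{-1}\alpha^*\Phi^j\|^2\le\sum_A\frac{|A|}{W_\ell(A)^2}\sum_{z\in A}|\Phi^j_{A\setminus z}|^2\lesssim\ell^d\,\|W_\ell^{-1/2}\Phi^j\|^2.
\end{equation}
Lemma~\ref{lem:sub} then shows that $\|W_\ell^{-1}(\alpha^*\Phi^j+\tilde\Phi^j)\|$ is finite and is $o(\ell^{d+1})$. The rest of $Y^j$ is of degree $2$, with coefficient $e_j\cdot(z+z')$ on $\{z,z'\}$. Its pairing with a neutral $f$ equals $\ell^{d+1}m_j(I_\ell f)$. This shows that $\Psi_j$ is well defined and proves~(ii).

\step2 Proof of~(i).

\noindent
Since $\nabla_bX^j=\gamma_b^j$, identity~\eqref{eq:com1} gives $\nabla_bY^j=\Pi_b\alpha^*\gamma_b^j+\tilde\psi_b^j$, and therefore
\begin{equation}\label{eq:fluxY}
c_b\nabla_bY^j=\Pi_b\alpha^*q_b^j+\varpi_b^j.
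\end{equation}
If $f$ is local, so is $\alpha f$, and $\alpha\nabla_bf=\nabla_b\alpha f$ by~\eqref{eq:com2}. Using~\eqref{eq:divfree}, we get
\[\Ec(Y^j,f)=\sum_b\la q_b^j,\nabla_b\alpha f\ra+\sum_b\la\varpi_b^j,\nabla_bf\ra=0.\]
By Step~1, $Y^j$ has finite norm for the weight $W_\ell^{-1}$. So does $\nabla Y^j$: this follows as in~\eqref{eq:create} from the bound $W_\ell(E\cup x)^2\ge e^{\kappa|E|}e^{\kappa(|x|+|z|)/\ell}$ for $z\in E\cup x$.

Let $Y$ be any formal series supported in degrees $\ge2$ that has these two finiteness properties and satisfies $\Ec(Y,\cdot)=0$ on local functions. Let $f\in Q\Ld^2$ with $\|f\|_\ell<\infty$. By~\eqref{eq:W1}, the form $\Ec$ is continuous when its two arguments are measured with the weights $W_\ell^{-1}$ and $W_\ell$. Approximating first $Y$ and then $T_sf$ by local functions, and using Lemma~\ref{lem:weight}, we obtain
\[\la Y,T_tf\ra-\la Y,f\ra=-\int_0^t\Ec(Y,T_sf)\,ds=0.\]
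The choice $Y_A=\mathbf 1_{|A|=n}$, for which $\nabla Y=0$, shows that $T_t$ preserves neutrality. The choice $Y=Y^j$ gives~(i).

\step3 Proof of~(iii).

\noindent
By definition of $J_i$, the number $\Psi_j(J_i)$ is the coefficient of the empty set in $(c_i-\la c_i\ra)\nabla_{(0,i)}Y^j$. This coefficient vanishes for $\nabla_{(0,i)}Y^j$, as $Y^j$ has no part of degree $1$, and it vanishes on the range of $\alpha^*$. By~\eqref{eq:fluxY}, we thus have $\Psi_j(J_i)=\la e_i,\varpi^j\ra$. Using $\varpi^j\perp\Gc$ and then $c\gamma^i\perp\Gc$, we find
\[\Psi_j(J_i)=\la\gamma^i,c'\gamma^j+c\tilde\psi^j\ra=\la\gamma^i,c'\gamma^j\ra,\]
and Lemma~\ref{lem:Dprime} completes the proof.
\end{proof}

\section{Long-time tail of the memory function}\label{sec:tail}

We now combine the last two sections to identify the long-time profile of neutral functions.

\begin{prop}\label{prop:profile}
For every neutral local function $f$,
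\[\lim_{\ell\uparrow\infty}\big\|\ell^{d+1}I_\ell T_{\ell^2}f-\Psi_j(f)H_j\big\|_*=0.\]
\end{prop}

\begin{proof}
We first prove an estimate between two scales and then iterate it.

\step1 There is a constant $C_0$ such that, for all $s\in\{2,4,8,\ldots\}$, all $\ell$ larger than some $\ell_0(s)$, and all neutral $g$,
\begin{equation}\label{eq:onestep}
\big\|s^{d+1}I_{s\ell}T_{(s^2-1)\ell^2}g-\ell^{-d-1}\Psi_j(g)H_j\big\|_*\le C_0s^{-\frac12}\|g\|_\ell.
\end{equation}

\noindent
Fix $s$, and consider a sequence $\ell\uparrow\infty$ and neutral functions $g_\ell$ with $\|g_\ell\|_\ell=1$. Along a subsequence, $I_\ell g_\ell$ converges weakly for $\|\cdot\|_*$ to some $F$ with $\|F\|_*\lesssim1$. The linear forms $F\mapsto\int F_n$ and $m_j$ are continuous for $\|\cdot\|_*$. Hence $\int F_n=0$ for all $n$, and $\ell^{-d-1}\Psi_j(g_\ell)\to m_j(F)$ by Proposition~\ref{prop:cons}(ii). By Proposition~\ref{prop:hom}, the left-hand side of~\eqref{eq:onestep} tends to $\|s^{d+1}R_sF-m_j(F)H_j\|_*$. By Lemma~\ref{lem:heat}, this is at most $Cs^{-1/2}$ with $C$ independent of $s$ and of the sequence. The claim follows by contradiction with $C_0:=2C$.

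\step2 Iteration.

\noindent
Let $\Theta(\ell)$ be the norm in the statement. It is locally bounded on $[1,\infty)$ by Lemma~\ref{lem:weight}. We apply~\eqref{eq:onestep} to $g=\ell^{d+1}T_{\ell^2}f$. By Proposition~\ref{prop:cons}, this function is neutral and $\ell^{-d-1}\Psi_j(g)=\Psi_j(f)$. Hence
\[\Theta(s\ell)\le C_fs^{-\frac12}(1+\Theta(\ell))\qquad\text{for all }\ell\ge\ell_0(s),\]
with $C_f$ independent of $s$. Choosing one $s$ with $C_fs^{-1/2}\le\frac12$, we deduce that $\Theta$ is bounded. The same inequality then gives $\limsup_{\ell\uparrow\infty}\Theta(\ell)\le C_fs^{-1/2}(1+\sup\Theta)$ for every dyadic $s$, and we let $s\uparrow\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:memory}]
The definition of $L$ gives $w=\sum_i(J_i-\tau_{-e_i}J_i)$. Since $T_t$ commutes with shifts,
\begin{equation}\label{eq:MK}
M(k,t)=\sum_{j,j'}(1-e^{-ik_j})(1-e^{ik_{j'}})\sum_xe^{-ik\cdot x}\la\tau_xJ_j,T_tJ_{j'}\ra.
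\end{equation}
Let $t=2\ell^2$ and $U_j^\ell:=\ell^{d+1}I_\ell T_{\ell^2}J_j$. By Propositions~\ref{prop:profile} and~\ref{prop:cons}(iii), $U_j^\ell$ converges to $\sqrt\chi\,D'_{jm}H_m$ for $\|\cdot\|_*$. For $z\in\R^d$, let $\tau_z$ also denote the translation of all variables by $z$ in $\Fk$. By self-adjointness of $T_t$,
\[\la\tau_xJ_j,T_tJ_{j'}\ra=\ell^{-2d-2}\la\tau_{x/\ell}U_j^\ell,U_{j'}^\ell\ra.\]
As $|y_1|+|y_1-z|\ge|z|$, the choice of the weight ensures
\begin{equation}\label{eq:offdiag}
|\la\tau_zF,G\ra|\le e^{-\kappa|z|}\|F\|_*\|G\|_*.
\end{equation}
We may therefore pass to the limit in the Riemann sums in~\eqref{eq:MK}. Locally uniformly on $\{|\operatorname{Im}\zeta|<\kappa\}$, we get
\[\ell^{d+4}M(\tfrac\zeta\ell,2\ell^2)\to\chi\,(D'\zeta)_m(D'\zeta)_{m'}\int_{\R^d}e^{-i\zeta\cdot z}\la\tau_zH_m,H_{m'}\ra\,dz.\]
Now $\la\tau_zH_m,H_{m'}\ra=-\frac12\partial_m\partial_{m'}(p_2^2)(z)$ and $p_2^2=(16\pi)^{-d/2}(\det D)^{-1/2}p_1$. The limit is thus
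\[\frac{\chi\,(\zeta\cdot D'\zeta)^2}{2(16\pi)^{d/2}\sqrt{\det D}}\,e^{-\zeta\cdot D\zeta}.\]
Taking $\zeta=k/\sqrt2$ and using $t^{2+d/2}=2^{2+d/2}\ell^{d+4}$, we obtain $\bar M(k)$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:MZ}}\label{app}

Let $\kappa$ be as in Lemma~\ref{lem:weight}. As in~\eqref{eq:offdiag}, we have $|\la\tau_xf,g\ra|\le e^{-\kappa|x|}\|W_1f\|\|W_1g\|$ for $f,g$ of mean zero. Lemma~\ref{lem:weight} with $\ell=1$ then shows that $S(x,t)$ and $\la\tau_xw,T_tw\ra$ are $O(e^{-\kappa|x|})$, locally uniformly in $t$. This gives continuity and analyticity. Both kernels are even in $x$, because the two semigroups are self-adjoint and commute with shifts.

Write $e^{tL}\xi_0=v(t)+u(t)$ with $v(t):=\sum_xS(x,t)\xi_x$ and $u(t)\in Q\Ld^2$. The functions $L\xi_x$ are the shifts of a local function of mean zero, so $L$ is bounded on the closed span of the $\xi_x$'s. For $g\in Q\Ld^2$ in the domain of $\Ec$, we have $\la\partial_tu,g\ra=-\Ec(u,g)+\la QLv,g\ra$, and $u(0)=0$. Duhamel's formula gives
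\[u(t)=\int_0^t\sum_zS(z,t-s)\,\tau_zT_sw\,ds.\]
We insert this into the identity $\partial_tS(x,t)=\la L\xi_x,v(t)\ra+\la\tau_xw,u(t)\ra$. The convolution kernel $\la L\xi_x,\xi_0\ra$ has symbol $-\omega$, so that~\eqref{eq:MZ} follows by taking Fourier transforms.
\qed

\end{document}
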